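\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\title{Pencils of conics and del Pezzo surfaces of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M20, 14G05; Secondary 14J26, 14J27}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Convention}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{comp}[thm]{Computation}

\begin{document}

\begin{abstract}
A del Pezzo surface of degree $2$ is known to be unirational if it has a rational point off the ramification curve of its anticanonical map. We treat points on that curve, over any field of characteristic different from $2$. One such point suffices unless it is a hyperflex of the branch quartic or is fixed by an involution of it, and two suffice unless one involution fixes both. So, outside an explicit proper closed subset of the moduli space, unirationality is equivalent to the existence of a rational point. In characteristic $0$, every such surface with five rational points is unirational. We also prove Mazur's conjecture on the real closure of the rational points for all del Pezzo surfaces of degree $2$.
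\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a field of characteristic different from $2$. A \emph{del Pezzo surface of degree $2$} over $k$ is a surface
\[
X:\quad w^2=f(x,y,z)
\]
in $\PP(1,1,1,2)$, where $f$ is a quartic form defining a smooth plane curve $R$. Forgetting $w$ gives a double cover $\pi:X\to\PP^2$, and we identify its ramification curve with $R$. The surface is \emph{unirational} if there is a dominant rational map $\PP^2\dashrightarrow X$ over $k$. A unirational surface has a rational point. The converse holds for del Pezzo surfaces of degree at least $3$, by work of Segre, Manin, Koll\'ar and others \cite{Man,Kol}, and it is a long-standing question whether it holds in degree $2$.

Over infinite fields, the known answers depend on where the point lies. Manin \cite[Theorem 29.4]{Man} treated a sufficiently general point. Salgado, Testa and V\'arilly-Alvarado \cite{STVA} showed that any point will do, except possibly a point of $R$ or a \emph{generalized Eckardt point}, that is, a point on four exceptional curves. Generalized Eckardt points were recently handled by Gao (see \cite[Theorem 3.1]{GM} for the statement). Over finite fields, every del Pezzo surface of degree $2$ is unirational \cite{STVA,FvL}. This leaves the points of $R$. Unlike generalized Eckardt points, they are present on every surface, so these results do not answer the question for any open set of moduli.

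The difficulty with a point $p\in R(k)$ is that the lines through it produce nothing new. Above a general line through $p$ lies an elliptic curve whose only visible point is $p$, and above the tangent line lies a curve whose normalization may have no rational points. We use conics instead. A conic meets $R$ in eight points, and if four of them come together at $p$, the curve above it has genus at most $1$. When $p$ is not a flex, such conics move in a pencil. After a quadratic base change by a rational curve, the two branches at $p$ become sections of an elliptic fibration, and the group law gives a third section. The work is to decide exactly when this section is new.

To state the answer, recall that a \emph{hyperflex} of $R$ is a point where the tangent line has contact of order $4$. By a \emph{reflection} of $R$ we mean an element of order $2$ in $\mathrm{PGL}_3(k)$ preserving $R$. A reflection fixes four geometric points of $R$ (Lemma~\ref{lem:refl}).

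\begin{thm}\label{thm:uni}
Let $X$ be a del Pezzo surface of degree $2$ over a field $k$ of characteristic different from $2$. Then $X$ is unirational in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item There is a point of $R(k)$ which is neither a hyperflex nor fixed by a reflection.
\item There are two distinct points of $R(k)$ such that no reflection fixes both.
\end{enumerate}
\end{thm}

A general quartic has no hyperflex and no involution, even over $\bar k$. Together with the earlier results, the theorem therefore answers the question on a dense open subset of the moduli space, and nearly answers it elsewhere.

\begin{cor}\label{cor:uni}
Let $X$ and $k$ be as in Theorem~\ref{thm:uni}.
\begin{enumerate}[label=(\roman*)]
\item If $R$ has no rational hyperflex and no reflection, then $X$ is unirational if and only if $X(k)\neq\varnothing$.
\item If $k$ has characteristic $0$ and $X$ is not unirational, then $X(k)$ is empty, or is a single hyperflex, or consists of points of $R$ fixed by one reflection. In particular, $X$ is unirational if and only if it has at least five rational points.
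\end{enumerate}
\end{cor}

(We cannot rule out the two nonempty possibilities in (ii), so the question stays open for two special families of surfaces; see Remark~\ref{rem:open}.)

Over $\QQ$, one can go on to ask which real points are limits of rational ones. Mazur \cite{Maz} conjectured that if a smooth variety over $\QQ$ has Zariski-dense rational points, then their closure in the real locus is a union of connected components. This fails in general \cite{CSS}, but it holds for smooth cubic surfaces by an argument going back to Swinnerton-Dyer \cite{SD}. In degree $2$, Demeio, Streeter and Winter \cite{DSW} showed that a general rational point gives weak approximation away from some finite set of places. The following result applies at all places.

\begin{thm}\label{thm:dense}
Let $X$ be a del Pezzo surface of degree $2$ over a number field $k$ with at least five rational points, and let $S$ be a finite set of places of $k$. Then the closure of $X(k)$ in $\prod_{v\in S}X(k_v)$ is open. In particular, Mazur's conjecture holds for every del Pezzo surface of degree $2$ over $\QQ$.
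\end{thm}

Producing points from a multisection of a genus one fibration is a standard technique \cite{BT}. Cheltsov and Tschinkel \cite{CT} apply it to the two branches above a point of tangency on a sextic double solid. The closest relative of Theorem~\ref{thm:uni}(i) known to us is the theorem of Salgado and van Luijk \cite{SvL} on density of rational points for del Pezzo surfaces of degree $1$ with a nodal anticanonical curve over the ground field. It does not apply here, since the blowup of $X$ at a point of $R$ is not a del Pezzo surface.

In Section~\ref{sec:ell}, we reduce unirationality to finding one rational curve, and write down the section that will supply it. In Section~\ref{sec:conics}, we apply this to two pencils of conics and prove Theorem~\ref{thm:uni} and Corollary~\ref{cor:uni}. Section~\ref{sec:dense} contains the proof of Theorem~\ref{thm:dense}, and Appendix~\ref{sec:comp} a numerical example.

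Throughout, maps and changes of coordinates are defined over $k$ unless we say otherwise.

\section{Elliptic fibrations and rational curves}\label{sec:ell}
We rely on the following two published results.

\begin{lem}[{\cite[Corollary 3.3]{STVA}, \cite{FvL}}]\label{lem:known}
Let $X$ be a del Pezzo surface of degree $2$ over $k$.
\begin{enumerate}[label=(\arabic*)]
\item If $X$ has a rational point lying neither on $R$ nor on four exceptional curves, then $X$ is unirational.
\item If $k$ is finite, then $X$ is unirational.
\end{enumerate}
\end{lem}

\begin{con}
In view of (2), we assume from now on that $k$ is infinite. We say that $X$ \emph{has a rational curve} if there is a nonconstant morphism $\PP^1\to X$ over $k$. Equivalently, $X$ has a nonconstant point over the rational function field $k(\nu)$.
\end{con}

\begin{lem}[{cf. \cite[Theorem 3.2]{STVA}}]\label{lem:curve}
If $X$ has a rational curve, then $X$ is unirational.
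\end{lem}
\begin{proof}
The image of $\PP^1$ has infinitely many rational points. It is not $R$, which has genus $3$, so only finitely many of them lie on $R$. There are finitely many exceptional curves, hence finitely many generalized Eckardt points. Now apply Lemma~\ref{lem:known}(1).
\end{proof}

Our rational curves come from Fermat's method for making a quartic a square.

\begin{ntn}\label{ntn:DN}
For a polynomial $g=g_4s^4+g_3s^3+g_2s^2+g_1s+g_0$, put
\begin{align*}
D(g)&=8g_4^2g_1-4g_4g_3g_2+g_3^3,\\
N(g)&=(4g_4g_2-g_3^2)^2-64g_4^3g_0.
\end{align*}
\end{ntn}

\begin{lem}\label{lem:fermat}
Let $K$ be a field of characteristic different from $2$, and let $g\in K[s]$ be a quartic with $g_4=\mu^2$ for some $\mu\in K^\times$.
\begin{enumerate}[label=(\arabic*)]
\item If $D(g)\neq0$, then $g(s_0)$ is a square in $K$ for $s_0=N(g)/(8g_4D(g))$.
\item If $D(g)=0$, then $g(2\kappa-s)=g(s)$ for $\kappa=-g_3/(4g_4)$.
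\end{enumerate}
\end{lem}
\begin{proof}
Let
\[
h(s)=\mu s^2+\frac{g_3}{2\mu}\,s+\frac{4g_4g_2-g_3^2}{8\mu^3}.
\]
Expanding the square gives
\[
g(s)-h(s)^2=\frac{8g_4D(g)\,s-N(g)}{64g_4^3}.
\]
In case (1), we get $g(s_0)=h(s_0)^2$. In case (2), $g-h^2$ is constant and $h(2\kappa-s)=h(s)$.
\end{proof}

\begin{rem}\label{rem:torsion}
If $g$ is separable, $w^2=g(s)$ is a curve of genus $1$ with two rational points $\infty_\pm$ at infinity. For a suitable labeling, the point $(s_0,h(s_0))$ is linearly equivalent to $2\infty_--\infty_+$. Case (2) is the case in which $\infty_+-\infty_-$ has order $2$.
\end{rem}

As a first application, we recover the known results for points off $R$. The first case of the proof below is classical, and the statement in the second case is Gao's theorem. We include the argument so that Corollary~\ref{cor:uni} depends on nothing beyond Lemma~\ref{lem:known}.

\begin{prp}\label{prp:off}
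If $X$ has a rational point outside $R$, then $X$ has a rational curve.
\end{prp}
\begin{proof}
Move the image of the point to $[1:0:0]$. After scaling $w$ and adding a linear form in $y,z$ to $x$, we have
\[
f=x^4+q_2x^2+q_3x+q_4,
\]
where $q_i$ is a form of degree $i$ in $y,z$. If $q_3\neq0$, then $x=(q_2^2-4q_4)/(4q_3)$ and $w=x^2+q_2/2$ define a rational curve with parameter $[y:z]$.

Suppose $q_3=0$, and let $\Delta=q_2^2-4q_4$, so that $f=(x^2+q_2/2)^2-\Delta/4$. Since $R$ is smooth, each of $q_4$ and $\Delta$ has four distinct zeros in $\PP^1(\bar k)$. Only finitely many points of $\PP^1$ are zeros of $q_4$ or are fixed by an involution permuting those zeros. Choose $y,z$ so that $[1:0]$ is not one of them. Then $q_4(s,1)$ is a quartic, with leading coefficient $e$ say, and $D(q_4(s,1))\neq0$ by Lemma~\ref{lem:fermat}(2) over $\bar k$.

Put $U=e\nu^2$ and
\[
g(s)=U\bigl(q_4(s,1)+Uq_2(s,1)+U^2\bigr).
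\]
Then $g_4=(e\nu)^2$, and $D(g)/U^3$ is a polynomial in $U$ with nonzero constant term $D(q_4(s,1))$. By Lemma~\ref{lem:fermat}(1), there are $s_0,Y\in k(\nu)$ with
\[
Y^2=U(U^2+aU+b),\qquad a=q_2(s_0,1),\quad b=q_4(s_0,1).
\]
If $Y=0$, then $(s_0,2U+a)$ is a $k(\nu)$-point of the genus $1$ curve $v^2=\Delta(s,1)$. It is therefore constant, which forces $U$ to be constant. So $Y\neq0$, and we may set
\[
T=U+\frac bU,\qquad x_0=\frac{U^2-b}{2Y}.
\]
Since $Y^2=U^2(T+a)$, we find
\[
x_0^2=\frac{T^2-4b}{4(T+a)},\qquad
x_0^4+ax_0^2+b=\left(\frac{T^2+2aT+4b}{4(T+a)}\right)^2.
\]
Thus $[x_0:s_0:1]$ lifts to a $k(\nu)$-point of $X$. If $s_0$ is constant, then so are $a$ and $b$, while $T$ is not, and the first formula shows that $x_0$ is nonconstant. In either case we have a rational curve.
\end{proof}

\section{The pencils of conics}\label{sec:conics}
We now turn to points of $R$, beginning with two elementary observations.

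\begin{lem}\label{lem:refl}
A reflection fixes exactly four points of $R(\bar k)$. In characteristic $0$, no point of $R$ is fixed by two different reflections.
\end{lem}
\begin{proof}
If a $3\times3$ matrix has scalar square $c\neq0$, then $c^3$ is the square of its determinant, so $c$ is a square. Hence a reflection is $z\mapsto-z$ in suitable coordinates. The form $f$ is even or odd in $z$, and it is irreducible, so
\[
f=ez^4+q_2(x,y)z^2+q_4(x,y).
\]
Smoothness gives $e\neq0$ and shows that $q_4$ has distinct zeros. The fixed points on $R$ are therefore the four points with $z=q_4=0$. In characteristic $0$, the stabilizer of a point in the finite group $\operatorname{Aut}(R_{\bar k})$ is cyclic, so it has at most one element of order $2$.
\end{proof}

\begin{lem}\label{lem:tangent}
Suppose the tangent line at $p\in R(k)$ meets $R$ transversally at some other rational point. Then $X$ has a rational curve. This applies in particular if $p$ is a flex but not a hyperflex.
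\end{lem}
\begin{proof}
Take $p=[0:1:0]$ with tangent line $z=0$, and write $f(x,y,0)=x^2q(x,y)$. By assumption, the quadratic form $q$ has a simple rational zero. So the conic $v^2=q(x,y)$ is smooth and has a rational point. It maps nonconstantly to $X$ by $z=0$, $w=xv$. If the tangent line has contact of order exactly $3$ at $p$, its remaining intersection with $R$ is rational and transversal.
\end{proof}

The first pencil consists of the conics having contact of order at least $4$ with $R$ at one point.

\begin{prp}\label{prp:one}
Let $p\in R(k)$ be a point which is not a flex. Then $X$ has a rational curve, or $p$ is fixed by a reflection.
\end{prp}
\begin{proof}
Take $p=[0:1:0]$ with tangent line $z=0$. In the chart $y=1$, the curve $R$ is given near $p$ by $z=\alpha x^2+\beta x^3+\cdots$ with $\alpha\neq0$. The conic
\[
(y-\beta x/\alpha)\,z=\alpha x^2
\]
meets $R$ at $p$ with multiplicity at least $4$. Using $y-\beta x/\alpha$ and $z/\alpha$ as new coordinates in place of $y$ and $z$, we may assume that this conic is $yz=x^2$.

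The conic is parameterized by $[s:s^2:1]$, with $p$ at $s=\infty$. So $f(s,s^2,1)$ has degree at most $8-4=4$, and it equals $B(s,s^2,1)$ for some quadratic form $B$. Then $f-z^2B$ vanishes on the conic, and
\begin{equation}\label{eq:AB}
f=(yz-x^2)A+z^2B
\end{equation}
for a quadratic form $A$. We have $A(p)\neq0$, since otherwise both terms would vanish to order $2$ at $p$ and $R$ would be singular there.

Now restrict $f$ to the conics $y=x^2+\lambda$ in the chart $z=1$, with $\lambda$ an indeterminate. By \eqref{eq:AB},
\[
g(s):=f(s,s^2+\lambda,1)=(\lambda A+B)(s,s^2+\lambda,1).
\]
This is a quartic over $k[\lambda]$. Its coefficients $g_4$ and $g_3$ are the coefficients of $y^2$ and $xy$ in $\lambda A+B$. Hence $g_3$ has degree at most $1$ in $\lambda$, and $g_4$ has degree exactly $1$ because $A(p)\neq0$. The equation $g_4(\lambda)=\nu^2$ therefore embeds $k(\lambda)$ in $K=k(\nu)$, and Lemma~\ref{lem:fermat} applies over $K$.

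If $D(g)\neq0$, then $[s_0:s_0^2+\lambda:1]$ lifts to a $K$-point of $X$. The function $y-x^2$ takes the nonconstant value $\lambda$ there, so $X$ has a rational curve.

If $D(g)=0$, then Notation~\ref{ntn:DN} shows that $g_4$ divides $g_3^3$ in $k[\lambda]$. Since $g_4$ is linear and $\deg g_3\leq1$, the ratio $\kappa=-g_3/(4g_4)$ lies in $k$. By Lemma~\ref{lem:fermat}(2), $f(x,y,1)$ is invariant under the substitution which sends $x$ to $2\kappa-x$ and preserves $y-x^2$. This substitution is the linear map
\[
[x:y:z]\longmapsto[\,2\kappa z-x\;:\;y-4\kappa x+4\kappa^2z\;:\;z\,],
\]
which is a reflection fixing $p$.
\end{proof}

The second pencil consists of the conics tangent to $R$ at two given points. It is available even when the points are hyperflexes.

\begin{prp}\label{prp:two}
Let $p,p'\in R(k)$ be distinct. Then $X$ has a rational curve, or some reflection fixes both $p$ and $p'$.
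\end{prp}
\begin{proof}
Assume that $X$ has no rational curve. Suppose first that one of the points, say $p'$, lies on the tangent line $\ell$ at the other. By Lemma~\ref{lem:tangent}, $\ell$ cuts out $2p+2p'$ on $R$. So $p$ is not a flex, and Proposition~\ref{prp:one} gives a reflection fixing $p$. It preserves $\ell$, so it also fixes $p'$.

Otherwise, we can take $p=[1:0:0]$ and $p'=[0:1:0]$, with tangent lines $y=0$ and $x=0$. Then $x^4,x^3z,y^4,y^3z$ do not occur in $f$, while $x^3y$ and $xy^3$ do occur, by smoothness. Writing $\lambda=xy$, we get
\begin{equation}\label{eq:two}
f(x,y,1)=ax^2+bx+c+b'y+a'y^2
\end{equation}
with $a,b,c,a',b'\in k[\lambda]$, where $a,a'$ have degree exactly $1$ and $b,b'$ have degree at most $1$. On the conic $xy=\lambda$, consider
\[
g(s)=s^2f(s,\lambda/s,1)=as^4+bs^3+cs^2+\lambda b's+\lambda^2a'.
\]
Embed $k(\lambda)$ in $k(\nu)$ by $a(\lambda)=\nu^2$. If $D(g)$ and $N(g)$ were both nonzero, Lemma~\ref{lem:fermat}(1) would give $s_0\neq0$ such that $[s_0:\lambda/s_0:1]$ lifts to a $k(\nu)$-point of $X$. This point is nonconstant, since $xy=\lambda$ there. Hence $D(g)N(g)=0$.

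Modulo $a$, we have $D(g)\equiv b^3$ and $N(g)\equiv b^4$. It follows that $b=\kappa a$ for some $\kappa\in k$. Exchanging $p$ and $p'$ gives $b'=\kappa'a'$ with $\kappa'\in k$. We deduce that
\begin{equation}\label{eq:irr}
a\text{ does not divide both $a'$ and $c$},
\end{equation}
because otherwise $a(xy)$ would divide \eqref{eq:two} and $R$ would be reducible. Substituting for $b$ and $b'$ gives
\begin{align*}
D(g)&=a^2\bigl(8\lambda\kappa'a'-4\kappa c+\kappa^3a\bigr),\\
N(g)&=a^2\bigl((4c-\kappa^2a)^2-64\lambda^2aa'\bigr).
\end{align*}
If $N(g)=0$, then $a$ divides $c$, and $aa'$ is a square, so $a$ divides $a'$ as well. This contradicts \eqref{eq:irr}. Thus $D(g)=0$, and by symmetry
\begin{equation}\label{eq:pair}
4\kappa c=\kappa^3a+8\lambda\kappa'a',\qquad
4\kappa'c=\kappa'^3a'+8\lambda\kappa a.
\end{equation}
These equations show that if one of $\kappa,\kappa'$ vanishes, so does the other. Suppose neither does. Eliminating $c$ from \eqref{eq:pair} yields
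\[
(\kappa\kappa'-8\lambda)(\kappa^2a-\kappa'^2a')=0.
\]
Then $a$ divides $a'$, and by \eqref{eq:pair} it divides $c$, contradicting \eqref{eq:irr} again. So $b=b'=0$. By \eqref{eq:two}, the map $[x:y:z]\mapsto[-x:-y:z]$ is a reflection, and it fixes $p$ and $p'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
By Lemma~\ref{lem:curve}, it is enough to find a rational curve. In case (i), use Lemma~\ref{lem:tangent} if the point is a flex and Proposition~\ref{prp:one} if it is not. In case (ii), use Proposition~\ref{prp:two}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uni}]
A unirational smooth projective surface has a rational point by the Lang--Nishimura lemma, and it has infinitely many if $k$ is infinite. Conversely, suppose $X$ is not unirational. By Proposition~\ref{prp:off} and Lemma~\ref{lem:curve}, $X(k)=R(k)$. Part (i) now follows from Theorem~\ref{thm:uni}(i), as does part (ii) when $X(k)$ has at most one element.

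If $X(k)$ has at least two elements, fix one of them, $p$. By Theorem~\ref{thm:uni}(ii), every other rational point is fixed by a reflection which also fixes $p$. By Lemma~\ref{lem:refl}, there is only one such reflection in characteristic $0$, and it fixes only four points of $R$.
\end{proof}

\begin{rem}\label{rem:open}
The surfaces for which we do not know whether a rational point implies unirationality all belong to the two families
\[
w^2=ex^4+z\,f_3(x,y,z)\qquad\text{and}\qquad w^2=ez^4+q_2(x,y)z^2+q_4(x,y),
\]
where $f_3$ is a cubic form and $q_4$ has a rational zero. They have dimensions $5$ and $4$ in the $6$-dimensional moduli space. Our construction fails for both. At a hyperflex, no smooth conic has contact of order $4$ with $R$. At the other fixed points of a reflection, the two sections differ by $2$-torsion (Remark~\ref{rem:torsion}), so the group law yields no third one.
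\end{rem}

\section{Density of rational points}\label{sec:dense}
In this section, $k$ is a number field and $S$ is a finite set of places. For a variety $V$ over $k$, we write $V_S=\prod_{v\in S}V(k_v)$, with the product of the analytic topologies.

We adapt the chord argument for cubic surfaces. As in \cite{DSW}, the chord is replaced by the genus $1$ curve through two points. Let $\Omega\subset X\times X$ be the Zariski-open set of pairs $(P,Q)$ such that $\pi(P)\neq\pi(Q)$ and the line $L$ through these points is transversal to $R$. Then $\pi^{-1}(L)$ is a smooth curve of genus $1$. Let $\beta(P,Q)$ be the unique point on it which is linearly equivalent to $2P-Q$. This defines a morphism $\beta:\Omega\to X$ over $k$.

\begin{lem}\label{lem:etale}
Let $K\supseteq k$ be a field and $Q\in X(K)$. There is a nonempty Zariski-open set $W\subseteq X_K$ such that the following hold for all $P\in W(K)$.
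\begin{enumerate}[label=(\arabic*)]
\item $(P,Q)\in\Omega$, and the point $Y=\beta(P,Q)$ satisfies $(P,Y)\in\Omega$ and $\beta(P,Y)=Q$.
\item The map $P'\mapsto\beta(P',Y)$ is \'etale at $P$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W$ be the open set of points $P$ such that $(P,Q)\in\Omega$ and $\pi(\beta(P,Q))$ differs from both $\pi(P)$ and $\pi(Q)$. In characteristic $0$, a general line $L$ through $\pi(Q)$ is transversal to $R$, whether or not $Q$ lies on $R$. Let $H$ be the class of a fiber of $\pi^{-1}(L)\to L$. A point $P\in\pi^{-1}(L)$ lies in $W$ unless
\[
\pi(P)=\pi(Q),\qquad 3P\sim H+Q,\qquad 2P\sim2Q,\qquad\text{or}\qquad 2P\sim H.
\]
This excludes finitely many points, so $W$ is nonempty. For $P\in W(K)$, the points $\pi(P)$, $\pi(Q)$, $\pi(Y)$ are distinct and lie on one transversal line, which gives (1).

For (2), let $\mathcal E\to C$ be the family of curves $\pi^{-1}(L)$, where $C\subset\PP^1$ parameterizes the lines through $\pi(Y)$ transversal to $R$. It is an elliptic scheme with zero section $Y$. Away from the points above $\pi(Y)$, the natural map $\mathcal E\to X_K$ is an open immersion, and its image contains $P$ and $Q$. Under this identification, $P'\mapsto\beta(P',Y)$ agrees near $P$ with multiplication by $2$ on $\mathcal E$, which is \'etale.
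\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $Z$ be the closure of $X(k)$ in $X_S$. By Corollary~\ref{cor:uni}(ii), $X$ is unirational, so there is an \'etale morphism $\varphi:V\to X$ from a nonempty open subset $V$ of the affine plane. By weak approximation, $V(k)$ is dense in $V_S$. Hence $Z$ contains $\varphi(V_S)$, which is nonempty and open by the inverse function theorem.

Next, $Z$ is stable under $\beta$. Indeed, $\Omega_S$ is open in $X_S\times X_S$, so a pair in $(Z\times Z)\cap\Omega_S$ is a limit of pairs in $\Omega(k)$, and $\beta$ is continuous.

Now let $Q=(Q_v)\in Z$. For each $v\in S$, let $W_v$ be the open set given by Lemma~\ref{lem:etale} for $Q_v$. A nonempty analytically open subset of $X(k_v)$ is Zariski-dense, so we can choose $P=(P_v)$ in the interior of $Z$ with $P_v\in W_v(k_v)$ for all $v$. Then $Y=\beta(P,Q)$ lies in $Z$, and so does $\beta(P',Y)$ for every $P'$ sufficiently close to $P$. By Lemma~\ref{lem:etale} and the inverse function theorem, these points fill a neighborhood of $\beta(P,Y)=Q$. Thus $Z$ is open.

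Finally, suppose $k=\QQ$ and $X(\QQ)$ is Zariski-dense, and let $S$ consist of the real place. Then $Z$ is open and closed in $X(\RR)$, so it is a union of connected components.
\end{proof}

\appendix
\section{Computations}\label{sec:comp}
We illustrate Proposition~\ref{prp:one} over $\QQ$ with $p=[0:1:0]$ and
\[
f=MA+z^2(xy-3z^2),\qquad M=yz-x^2,\quad A=x^2+xy+y^2.
\]
On the tangent line $z=0$ we have $f=-x^2A$, so $p$ is the only real point of $X$ above that line. Nothing in this appendix is used in the proofs.

\begin{comp}
The quartic is smooth, because its reduction modulo $2$ is. In characteristic $2$,
\[
f_x=y(M+z^2),\qquad f_y=zA+x(M+z^2),\qquad f_z=yA.
\]
If $y=0$, then $f=0$ gives $x=z$, and $f_y=x^3\neq0$. A singular point with $y\neq0$ has $A=0$ and $M=z^2$, so we may take $x=1$ and $y^3=1$. Then $f=z^2(y+z^2)$, so $z=0$ or $z=y^2$. Neither value satisfies $M=z^2$.
\end{comp}

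\begin{comp}
The restriction of $f$ to the pencil is
\[
g(s)=\lambda s^4+(\lambda+1)s^3+(2\lambda^2+\lambda)s^2+(\lambda^2+\lambda)s+\lambda^3-3.
\]
Here $D(g)$ equals $1$ at $\lambda=0$, so it is nonzero and $X$ is unirational. For $\nu=2$ and $\lambda=4$, we have $D(g)=-195$ and $N(g)=53745$. This gives the rational point
\[
x=-\frac{3583}{416},\qquad y=x^2+4,\qquad z=1,\qquad w=2x^2+\frac54x+\frac{551}{64}.
\]
\end{comp}

\end{document}
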